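\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand \R {\mathbb{R}}
\newcommand \Oh {\mathcal{O}}
\newcommand \U {\mathcal{U}}
\newcommand \D {\partial}
\newcommand \eps {\varepsilon}
\newcommand \one {\mathbf{1}}
\newcommand \wK {\widehat K}
\DeclareMathOperator \supp {supp}
\DeclareMathOperator \dist {dist}
\DeclareMathOperator \WF {WF}
\DeclareMathOperator \Op {Op}
\DeclareMathOperator \Id {Id}
\newtheorem{lem}{Lemma}

\title[Local smoothing without the pressure condition]
{Local smoothing for scattering manifolds without the pressure condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a logarithmic resolvent estimate, and hence local smoothing, on scattering manifolds of any dimension whose trapped set is hyperbolic and contains no unstable arc. No condition on the topological pressure is imposed. We assume instead that the unstable expansion rates are pinched, or that one of them dominates the others. We linearize the propagator on phase space balls slightly larger than $\sqrt h$, and apply an uncertainty principle for non-conformal sets, which we derive from a theorem of Holmgren type.
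\end{abstract}

\maketitle

\section{Introduction}

In this paper, we remove the pressure condition from the resolvent and local smoothing estimates on scattering manifolds, for a large class of hyperbolic trapped sets. Datchev \cite{da} proved these estimates when the topological pressure satisfies $\mathcal P(1/2)<0$, using a bound of Nonnenmacher-Zworski \cite{nz} near the trapped set and one of Cardoso-Vodev \cite{cv} near infinity. We keep the second ingredient, and replace the first by an uncertainty principle in the spirit of Dyatlov-Zahl \cite{dza} and Bourgain-Dyatlov \cite{bd}. The argument works in all dimensions and in variable curvature.

Our result is the following (notation is explained in Section \ref{pre}).

\medskip
\textbf{Theorem.} \textit{Let $X$ be a scattering manifold with boundary defining function $x$. Suppose that the trapped set $K\subset S^*X^\circ$ of the geodesic flow $\varphi_t$ is hyperbolic, and write $A_t=d\varphi_t|_{E^u}$ and $m(A_t)=\|A_t^{-1}\|^{-1}$. Assume that one of the following holds on $K$, for all $t\ge0$:}
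\begin{enumerate}
\item[(i)] \textit{$\|A_t\|\le C\,m(A_t)^\kappa$ with $1\le\kappa<2$. In this case put $F=E^u$.}
\item[(ii)] \textit{$\|A_t|_{F'}\|\le Ce^{-ct}\|A_t|_F\|$, where $c>0$ and $E^u=F\oplus F'$ is a continuous invariant splitting with $\dim F=1$.}
\end{enumerate}
\textit{Assume in addition that}
\begin{enumerate}
\item[(iii)] \textit{every $C^1$ curve in $K$ which lies in an unstable manifold and is tangent to $F$ is constant.}
\end{enumerate}
\textit{Then, given $\eps,z_0,\beta_0>0$, we have}
\begin{equation}\label{theo}
\left\|x^{\frac12+\eps}(-\Delta_g-z-i\beta)^{-1}x^{\frac12+\eps}\right\|_{L^2(X)\to L^2(X)}\le C\frac{\log(2+z)}{\sqrt z}
\end{equation}
\textit{uniformly in $z\ge z_0$ and $0<\beta\le\beta_0$. Moreover, if $W\in C^\infty(X;[0,1])$ equals $1$ near $\D X$ and vanishes near the projection of $K$, then there is $\gamma>0$ such that, for small $h$ and $0\le\nu\le\gamma$,}
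\begin{equation}\label{strip}
\left\|(-h^2\Delta_g-iW-1+ih\nu)^{-1}\right\|_{L^2(X)\to L^2(X)}\le Ch^{-1-C\nu}\log(1/h).
\end{equation}

None of the hypotheses asks for $K$ to have small Hausdorff dimension. Condition (iii) holds whenever $K$ has topological dimension one. Hyperbolicity and (i) hold if the sectional curvatures on the projection of $K$ lie in $[-b^2,-a^2]$ with $0<a\le b<2a$. For example, the theorem applies if $X$ is obtained by attaching a conic end to the core of a real hyperbolic Schottky manifold, whatever the dimension of its limit set, and to all small perturbations of the metric on that core. If $\dim X=2$, then (i) and (iii) are automatic.

By Bony-Burq-Ramond \cite{bbr}, the logarithm in \eqref{theo} is unavoidable in the presence of trapping. The bound \eqref{strip} can take the place of the Nonnenmacher-Zworski bound in the gluing theorem of Datchev-Vasy \cite[Theorem 2.1]{dv}. It then gives a resonance-free strip at high energy when $X$ is Euclidean outside a compact set.

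The estimate \eqref{theo} yields local smoothing with an arbitrarily small loss:
\begin{equation}\label{smooth}
\int_0^T\left\|x^{\frac12+\eps}e^{it\Delta_g}u\right\|^2_{H^{\frac12-\eta}(X)}dt\le C_{\eta,T}\|u\|^2_{L^2(X)},\qquad\eta>0.
\end{equation}

Zworski \cite[Conjecture 3]{z2} conjectured that hyperbolic trapping produces a spectral gap regardless of the pressure. This was proved by Bourgain-Dyatlov \cite{bd} for convex cocompact hyperbolic surfaces, by Vacossin \cite{va} for obstacles and potentials in the plane, and by Tao \cite{ta} for negatively curved even asymptotically hyperbolic surfaces. Wang \cite{wa} obtained resolvent estimates on such surfaces without evenness. In higher dimensions, the earlier results we know for fractal trapped sets of arbitrary pressure concern locally symmetric spaces. Using the uncertainty principle of Cohen \cite{co}, Tao \cite[Theorem A.1]{ta} treated real hyperbolic manifolds whose limit set contains no circle. Cunningham \cite{cu} treated complex hyperbolic manifolds whose limit set contains no complex circle. The trapped sets in these two results satisfy (i), (iii) and (ii), (iii) respectively. What is new here is variable curvature in dimension three and above, where the stable and unstable distributions are not smooth and the flow is not conformal on them.

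We do not prove the conjecture in full. Our hypotheses allow positive pressure, but they do not follow from $\mathcal P(1/2)<0$, and we do not know whether the alternative (i)/(ii) can be omitted. We show in Section \ref{near} that (iii) cannot be omitted from the microlocal estimate behind the theorem, even when $\mathcal P(1/2)=0$. The example is a closed manifold, so it leaves the conjecture itself open.

The passage from unique continuation to a power gain by induction on scales follows \cite{bd,co}. The use of a fastest direction in case (ii) comes from Dyatlov-J\'ez\'equel \cite{dj} and Athreya-Dyatlov-Miller \cite{adm}, and is also the basis of \cite{cu}. We use neither the Beurling-Malliavin theorem nor an anisotropic calculus. Our exponents come from a compactness argument and are not explicit.

\section{Preliminaries}\label{pre}

Throughout, $X$ is a compact connected manifold of dimension $d+1\ge2$ with nonempty boundary and interior $X^\circ$. The metric is a scattering metric in the sense of Melrose \cite{me}: near $\D X$ we have $g=x^{-4}dx^2+x^{-2}h'$, where $h'$ is smooth and restricts to a metric on $\D X$. We put $P=-h^2\Delta_g$ and $L=\log(1/h)$. We write $\pi$ for the projection $T^*X^\circ\to X^\circ$, and $B(r)$ for the closed ball of radius $r$ about the origin of a Euclidean space. Positive constants $C$ and $c$ may vary from one occurrence to the next.

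Let $\varphi_t$ be the Hamiltonian flow of $|\zeta|_g^2/2$. Let $\Gamma_\mp\subset T^*X^\circ\setminus0$ be the set of points whose trajectories stay bounded as $t\to\pm\infty$, and put
\[\wK=\Gamma_+\cap\Gamma_-,\qquad K=\wK\cap S^*X^\circ.\]
The sets $\Gamma_\pm$ are closed and $K$ is compact, since no geodesic is trapped near $\D X$ (see \cite[Lemma 1]{da}). Hyperbolicity means that over $K$ the tangent bundle of $S^*X^\circ$ splits continuously into the flow direction and invariant subbundles $E^u$, $E^s$, which are exponentially contracted in the past and in the future respectively.

We extend these bundles to $\wK$ by dilation, and only consider points with $\frac12\le|\zeta|_g\le2$. Let $E^0$ be spanned by the flow direction and the radial direction. The bundles $E^u$ and $E^s$ are isotropic, have rank $d$, and are symplectically orthogonal to $E^0$. The symplectic form identifies $E^s$ with the dual of $E^u$, and we use dual norms. Thus $d\varphi_{-t}|_{E^s(q)}$ is the transpose of $A_t(\varphi_{-t}q)$.

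We use the standard theory of locally maximal hyperbolic sets (see \cite{kh} and \cite[Section 4]{nz}). Near $K$, the set $\Gamma_-$ is a union of leaves $\mathcal W^{cs}(q)$, $q\in\wK$, obtained by flowing and dilating the local stable manifolds. These have uniformly bounded curvature and are tangent to $E^s\oplus E^0$ at points of $\wK$. There is a similar description of $\Gamma_+$. If $q,q'\in\wK$ are close, then $\mathcal W^{cs}(q')$ meets the local unstable manifold of $q$ transversally at a point of $\wK$, at distance $\Oh(\dist(q,q'))$ from $q$.

It follows that we can fix a large $t_0$ with $m(A_{t_0})\ge10$, and then an arbitrarily small open metric neighborhood $\U$ of $K$ in $T^*X^\circ$, with the following properties. Writing $\varphi=\varphi_{t_0}$, we have for $\rho\in\overline\U$
\begin{equation}\label{dist}
\begin{gathered}
\dist(\varphi^{\pm1}\rho,\Gamma_\mp)\ge2\dist(\rho,\Gamma_\mp),\\
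\dist(\rho,\wK)\le C\dist(\rho,\Gamma_+)+C\dist(\rho,\Gamma_-),
\end{gathered}
\end{equation}
and also
\begin{equation}\label{block}
\varphi^{-1}(\overline\U\cap\Gamma_+\cap S^*X^\circ)\subset\U.
\end{equation}

The first lemma is the usual invariant section argument \cite{hps}.

\begin{lem}\label{holder}
The bundles $E^u$ and $E^s$ are H\"older continuous on $\wK$ with some exponent $\alpha\in(0,1]$. In case (i) we may take $\alpha=1$.
\end{lem}

\begin{proof}
By dilation and the time reversal $\zeta\mapsto-\zeta$, it suffices to consider $E^s$ on $K$. It lies in the contact distribution, which is smooth and invariant. Let $a(q,q')$ be the angle between $E^s(q)$ and $E^s(q')$. For fixed $t$ and sufficiently close $q,q'$,
\begin{gather*}
a(q,q')\le Cm(A_t(q))^{-2}a(\varphi_tq,\varphi_tq')+C_t\dist(q,q'),\\
\dist(\varphi_tq,\varphi_tq')\le C\|A_t(q)\|\dist(q,q'),
\end{gather*}
where $C$ is independent of $t$. Choose $t$ and $\alpha$ so that $m(A_t)^{-2}\|A_t\|^\alpha$ is small everywhere on $K$. In case (i) this is possible with $\alpha=1$. Then $S_\delta=\sup a(q,q')/(\dist(q,q')^\alpha+\delta)$ satisfies $S_\delta\le\frac12S_\delta+C_t'$ for all $\delta>0$, which gives the claim.
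\end{proof}

In case (ii) we put $\kappa=1$. In both cases we can then fix exponents $\sigma$ and $\mu$ with
\begin{equation}\label{exps}
\sigma=\frac1{2+\alpha}\in\left[\tfrac13,\tfrac12\right),\qquad\frac\kappa{1+\kappa}<\mu<1-\sigma=\sigma(1+\alpha).
\end{equation}

Parametrize the local unstable manifold of $q\in\wK$ by a map $\Phi_q$ defined on $B(2\eps_1)\subset E^u(q)$, with $\Phi_q(0)=q$ and $d\Phi_q(0)=\Id$, depending continuously on $q$ in the $C^\infty$ topology. Put
\[\Lambda^u_q=\{v\in B(\eps_1):\Phi_q(v)\in\wK\},\qquad J_n(v)=d(\varphi_n\circ\Phi_q)(v).\]
In case (i), we call every linear isomorphism $D\colon\R^d\to E^u(q)$ \textit{admissible}. In case (ii), only multiples of isometries are admissible. The next lemma is a form of nonstationary linearization (compare \cite{gk}).

\begin{lem}\label{lin}
There is $\eps_0>0$ with the following property. Let $v\in\Lambda^u_q$, let $D$ be admissible, and put $q_t=\varphi_t\Phi_q(v)$ and $r_t=\|J_t(v)D\|$. If $n\ge0$ is an integer and $r_n\le\eps_0$, then
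\[\Psi_n(w)=\Phi_{q_n}^{-1}\circ\varphi_n\circ\Phi_q(v+Dw)\]
is defined for $w\in B(1)$, and $\|\Psi_n-J_n(v)D\|_{C^2}\le Cr_n^2$.
\end{lem}

\begin{proof}
For $t\le n$ we have $r_t\le r_n/m(A_{n-t}(q_t))\le Ce^{-c(n-t)}r_n$. We claim that, for every $n$,
\begin{equation}\label{tame}
\sum_{t=0}^n\|A_{n-t}(q_t)\|\,r_t^2\le Cr_n^2.
\end{equation}
In case (i), the term with index $t$ is at most $Cm(A_{n-t}(q_t))^{\kappa-2}r_n^2$, and these bounds are summable. In case (ii), $\|A_t\|$ is comparable to the multiplicative quantity $\|A_t|_F\|$. Hence $\|A_{n-t}(q_t)\|r_t\le Cr_n$, and \eqref{tame} follows again.

Write $\Phi_{q_{t+1}}^{-1}\circ\varphi_1\circ\Phi_{q_t}=A_1(q_t)+N_t$, where $N_t$ vanishes to second order at $0$. Then
\[\Psi_n-J_n(v)D=A_n(q_0)(\Psi_0-J_0(v)D)+\sum_{t<n}A_{n-t-1}(q_{t+1})\,N_t\circ\Psi_t.\]
We have $\|\Psi_0-J_0(v)D\|_{C^2}\le Cr_0^2$. As long as $\|\Psi_t-J_t(v)D\|_{C^2}\le r_t$, we also have $\|N_t\circ\Psi_t\|_{C^2}\le Cr_t^2$. For small $\eps_0$, the lemma now follows from \eqref{tame} by induction.
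\end{proof}

We say that $w$ is a \textit{limit of points} of sets $S_i$ if $\dist(w,S_i)\to0$. Hypothesis (iii) enters only through the following lemma.

\begin{lem}\label{seg}
Let $v_i\in\Lambda^u_{q_i}$, and let $D_i$ be admissible with $\|D_i\|\to0$. Let $n_i$ be the largest integer for which $T_i=J_{n_i}(v_i)D_i$ has norm at most $\eps_0$, so that $\|T_i\|\ge c$. Let $\omega$ be a unit vector such that every $s\omega$ with $|s|\le\frac12$ is a limit of points of $D_i^{-1}(\Lambda^u_{q_i}-v_i)$. Then $T_i\omega\to0$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{lin}, along a subsequence the maps $w\mapsto\varphi_{n_i}\Phi_{q_i}(v_i+D_iw)$ converge in $C^1(B(1))$ to a map $\Psi$ into an unstable manifold, with $d\Psi(0)\omega\ne0$. The curve $s\mapsto\Psi(s\omega)$, $|s|\le\frac12$, is nonconstant and lies in $\wK$. In case (ii), $d\Psi(s\omega)$ is a limit of maps $J_{n_i}(v_i')D_i$ with $v_i'\in\Lambda^u_{q_i}$ and $n_i\to\infty$. By domination its range lies in $F$. After a dilation, the curve contradicts (iii).
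\end{proof}

By time reversal, Lemmas \ref{lin} and \ref{seg} have stable versions, with $\varphi_{-n}$ in place of $\varphi_n$ and with sets $\Lambda^s_q\subset E^s(q)$.

Next we attach to each $v\in\Lambda^u_q$ and each integer $k\ge1$ a Euclidean norm on $E^u(q)$. In case (i), let $n(v,k)$ be the least integer $n\ge0$ with $m(J_n(v))\ge2^k$, and put $|y|_{v,k}=|J_{n(v,k)}(v)y|$. In case (ii), put $|y|_{v,k}=2^k|y|$.

\begin{lem}\label{norms}
For $k'\ge k$ we have
\begin{equation}\label{n1}
2^k|y|\le|y|_{v,k}\le C2^{\kappa k}|y|,\qquad|y|_{v,k'}\ge c\,2^{c(k'-k)}|y|_{v,k}.
\end{equation}
If $R\ge2$, and some $y$ satisfies both $|y-v|_{v,k}\le R$ and $|y-v'|_{v',k}\le R$, then
\begin{equation}\label{n2}
R^{-C}|\cdot|_{v,k}\le|\cdot|_{v',k}\le R^C|\cdot|_{v,k}.
\end{equation}
\end{lem}

\begin{proof}
Only case (i) needs a proof. By minimality, $m(J_{n(v,k)}(v))$ is comparable to $2^k$, and so $n(v,k')-n(v,k)\ge c(k'-k)-C$. This and (i) give \eqref{n1}.

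For \eqref{n2}, suppose that $n=n(v,k)\le n'=n(v',k)$. Choose an integer $l\le C\log R$ such that $m(A_s)\ge R/\eps_0$ for $s\ge l$, and put $t=\max(n-l,0)$. If $t>0$, then $|J_t(v)(y-v)|$ and $|J_t(v')(y-v')|$ are at most $\eps_0$. Apply Lemma \ref{lin} at $v$ and at $v'$, with $D$ equal to $\eps_0J_t^{-1}$ composed with an isometry. It shows that the norms $|J_t(v)\,\cdot\,|$ and $|J_t(v')\,\cdot\,|$ are both comparable to $|J_t(y)\,\cdot\,|$, hence to each other. If $t=0$ they are comparable trivially. It follows that $m(J_t(v'))\ge2^kR^{-C}$, so that $n'-t\le C\log R$. Thus both norms in \eqref{n2} are within a factor $R^C$ of $|J_t(v)\,\cdot\,|$.
\end{proof}

Finally we check the assertion about surfaces. If $d=1$, then (i) holds with $\kappa=1$. Suppose that $K$ contains an unstable arc. Its forward images accumulate on a point whose whole unstable manifold lies in $K$. The set $K'$ of all such points is compact and invariant. The local stable manifolds of its points fill a neighborhood of $K'$ in $S^*X^\circ$, and this neighborhood shrinks to $K'$ under the flow. Since the flow preserves volume, $K'$ must be open. This is impossible, because $S^*X^\circ$ is connected and noncompact.

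\section{An uncertainty principle}

We begin with a unique continuation statement. A unit vector $\omega$ is an \textit{exterior normal} to a closed set $S\subset\R^d$ if, for some $y_0\in S$ and $r>0$, the open ball of radius $r$ about $y_0+r\omega$ misses $S$. The lemma below is a version, along a sequence of scales, of the microlocal Holmgren theorem \cite[Theorem 8.5.6]{ho}. The proof adapts the FBI transform method of \cite{sj}. For $d=1$ it is close to Beurling's gap theorem (see \cite{ko}).

\begin{lem}\label{holm}
Let $f\in\mathcal S'(\R^d)$, and let $\omega$ be an exterior normal to $\supp f$. Then $\dist(R\omega,\supp\hat f)=o(|R|)$ as $R\to\pm\infty$.
\end{lem}

\begin{proof}
After a translation and, if necessary, a complex conjugation, we may assume that $y_0=0$ and $R\to+\infty$. Suppose that $\dist(R\omega,\supp\hat f)\ge aR$ along a sequence, with $0<a\le1$. Decrease $r$ so that $r\le a/4$. For $\zeta\in\mathbb C^d$ put
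\[f_R(\zeta)=\int e^{-R(\zeta-w)^2/2}f(w)\,dw=(2\pi R)^{-d/2}\int e^{i\zeta\cdot\xi-|\xi|^2/2R}\hat f(\xi)\,d\xi.\]
Cut off the two integrands to the $R^{-1}$-neighborhoods of $\supp f$ and $\supp\hat f$. This gives, locally uniformly in $(y,\eta)$,
\begin{multline*}
R^{-1}\log|f_R(y-i\eta)|\le\tfrac12|\eta|^2+o(1)\\
-\tfrac12\max\left\{\dist(y,\supp f),\,\dist(\eta,R^{-1}\supp\hat f)\right\}^2.
\end{multline*}

Fix small $\delta,\delta'>0$. For $|y|\le\delta'$, consider the subharmonic function
\[p(s,t)=R^{-1}\log|f_R(y+(s-it)\omega)|+\tfrac12(s^2-t^2)\]
on the rectangle $-\delta\le s\le r-\delta$, $|t|\le2$. For $0\le s\le r$ we have $\dist(y+s\omega,\supp f)\ge s-\delta'$. Hence $p\le\frac12\delta^2+r\delta'+o(1)$ on the whole rectangle. On the segment $s=r-\delta$, $|t-1|\le a/2$, we have
\[p\le\tfrac12r^2-\tfrac18a^2+o(1)\le-\tfrac1{16}a^2.\]
By Hopf's lemma, the harmonic measure of this segment at $(0,0)$ is at least $c\delta$, with $c$ independent of $\delta$. Therefore
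\[p(0,0)\le\tfrac12\delta^2+r\delta'-\tfrac1{16}ca^2\delta+o(1).\]
Choose $\delta$ and then $\delta'$ so small that the right side is negative. Then $f_R$ is exponentially small on $B(\delta')$ along our sequence. Since $(R/2\pi)^{d/2}f_R\to f$ in $\mathcal S'$, we conclude that $0\notin\supp f$, a contradiction.
\end{proof}

We now prove the uncertainty principle. When the flow is not conformal, the holes in $\Lambda^u_q$ are thin ellipsoids, and the line porosity required in \cite{co} need not hold. We use the norms $|\cdot|_{v,k}$ to deal with this. A compactness argument was used in a related problem by Jaye-Mitkovski \cite{jm}.

\begin{lem}\label{fup}
There is $\theta>0$ with the following property. Let $q\in\wK$, and put $Y=\Lambda^u_q\cap B(h^{1/4})$ and $Z=\Lambda^s_q\cap B(h^{1/4})$. If $f\in L^2(E^u(q))$ has semiclassical Fourier transform supported in $Z+B(h^\mu)$, then
\[\|f\|_{L^2(Y+B(h^\mu))}\le Ch^\theta\|f\|_{L^2}.\]
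\end{lem}

\begin{proof}
By \eqref{exps} we can fix $1-\mu<\sigma_1<\sigma_2<\mu/\kappa$. Let $k_-\le k\le k_+$ be the range of integers with $h^{-\sigma_1}\le2^k\le h^{-\sigma_2}$. By Lemma \ref{norms} there is $R_0$ such that
\begin{equation}\label{R0}
k'\ge k,\quad|y-v'|_{v',k'}\le1,\quad|v'-v|_{v,k}\le1\quad\Longrightarrow\quad|y-v|_{v,k}\le R_0.
\end{equation}

We claim that for every integer $N>d$ and every $\delta_0>0$ there is $\delta>0$ such that, for $h<\delta$, $k_-\le k\le k_+$, $v\in Y$, and all $q$ and $f$ as in the statement,
\begin{equation}\label{local}
\int_{|y-v|_{v,k}\le R_0}|f|^2dy\le\int\frac{\delta_0+\delta^{-1}\one_H(y)}{(2+|y-v|_{v,k})^{2N}}\,|f|^2dy.
\end{equation}
Here $H=H(v,k,\delta)$ is the set of $y$ with $|y-v'|_{v,k}>\delta$ for all $v'\in Y$. We prove \eqref{local} in Steps 1--3, and sum it in Step 4.

\textbf{Step 1.} Suppose that \eqref{local} fails along a sequence with $\delta_i\to0$, and index all the data by $i$. We may assume that $q_i\to q$. Let $D_i\colon\R^d\to E^u(q_i)$ satisfy $|D_iw|_{v_i,k_i}=|w|$. In case (ii), arrange that the isometries $2^{k_i}D_i$ converge. Put
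\[E_i=h_i(D_i^T)^{-1}\colon\R^d\to E^s(q_i).\]
By \eqref{n1} and the choice of $\sigma_1,\sigma_2$, the quantities $\|D_i\|$, $\|E_i\|$ and $h_i^\mu\|E_i^{-1}\|$ tend to zero. In particular, the Fourier transform of $g_i(w)=f_i(v_i+D_iw)$ is supported within distance $o(1)$ of $E_i^{-1}Z_i$.

Fix $\phi\in C_0^\infty(\R^d)$ equal to $1$ on $B(R_0)$, and let $H_i'=D_i^{-1}(H_i-v_i)$. Define
\[\|g\|_\xi=\left\|\langle-i\nabla-\xi\rangle^{-N}\langle w\rangle^{-N}g\right\|_{L^2}.\]
Then $\int\|g\|_\xi^2\,d\xi=C\|\langle w\rangle^{-N}g\|^2_{L^2}$. The failure of \eqref{local} and Plancherel's theorem therefore give
\[\int\left(\delta_0\|g_i\|_\xi^2+\delta_i^{-1}\|\one_{H_i'}g_i\|_\xi^2\right)d\xi<C\int|\widehat{\phi g_i}(\xi)|^2d\xi.\]
Choose $\xi_i$ at which the same inequality holds between the integrands, and put
\[\tilde g_i=e^{-i\xi_i\cdot w}g_i/\widehat{\phi g_i}(\xi_i).\]
Then $\int\phi\tilde g_i=1$, the norms $\|\tilde g_i\|_0$ are bounded, and $\|\one_{H_i'}\tilde g_i\|_0\to0$. A subsequence of $\tilde g_i$ converges in $\mathcal S'$ to some $g\ne0$, and:
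\begin{itemize}
\item every point of $\supp g$ is a limit of points of $D_i^{-1}(Y_i-v_i)$;
\item every point of $\supp\hat g$ is a limit of points of $E_i^{-1}Z_i-\xi_i$.
\end{itemize}

\textbf{Step 2.} We show that $\supp g$ is invariant under translations along a line. Fix $\xi_*\in\supp\hat g$, and choose $u_i\in Z_i$ with $E_i^{-1}u_i-\xi_i\to\xi_*$. Let $R_i\to\infty$ so slowly that $R_i\|E_i\|\to0$, and that $(\supp\hat g-\xi_*)\cap B(R_i)$ lies within distance $1$ of $E_i^{-1}(Z_i-u_i)$. Let $T_i$ be the maps given by the stable version of Lemma \ref{seg} for the points $u_i$ and the admissible maps $R_iE_i$. Passing to a subsequence, we have $T_i\to T\ne0$.

Let $\omega$ be an exterior normal to $\supp g$. By Lemma \ref{holm}, every $s\omega$ with $|s|\le\frac12$ is a limit of points of $(R_iE_i)^{-1}(Z_i-u_i)$. Hence $T\omega=0$ by Lemma \ref{seg}.

In case (i), let $e$ be any unit vector orthogonal to $\ker T$. In case (ii), let $e$ be a unit vector which $\lim2^{k_i}D_i$ maps into $F(q)$. In that case, duality and domination give
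\[|d\varphi_{-n}\eta|\ge c\,\|d\varphi_{-n}|_{E^s}\|\,|\eta(e_F)|,\qquad\eta\in E^s,\]
where $e_F$ is a unit vector in $F$ at the base point of $\eta$. It follows that $|T\omega|\ge c|\omega\cdot e|$.

In both cases, then, every exterior normal to $\supp g$ is orthogonal to $e$. The gradient of the Lipschitz function $\dist(\cdot,\supp g)$ is almost everywhere either zero or an exterior normal. So this function is constant in the direction $e$, and $\supp g+\R e=\supp g$. (This last argument is a special case of Bony's invariance theorem; see \cite[Section 8.5]{ho}.)

\textbf{Step 3.} Fix $w_0\in\supp g$, and choose $v_i'\in Y_i$ with $D_i^{-1}(v_i'-v_i)\to w_0$. Every point of $\R e$ is a limit of points of $D_i^{-1}(Y_i-v_i')$. Lemma \ref{seg}, applied to $v_i'$ and $D_i$, gives maps $T_i'=J_{n_i}(v_i')D_i$ with $T_i'e\to0$.

In case (i), \eqref{n2} shows that $J_{n(v_i',k_i)}(v_i')D_i$ and its inverse are bounded. Hence $n_i=n(v_i',k_i)+\Oh(1)$, and the inverses of the $T_i'$ are bounded. In case (ii), the direction of $D_ie$ converges to $F(q)$, so $|T_i'e|\ge c\|T_i'\|\ge c$. Either way we have a contradiction, and \eqref{local} is proved.

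\textbf{Step 4.} Let $\tau(y)$ be the largest $k\in[k_-,k_+]$ such that $|y-v|_{v,k}\le1$ for some $v\in Y$. If there is no such $k$, put $\tau(y)=k_-$. Since $\kappa\sigma_2<\mu$, \eqref{n1} shows that $\tau=k_+$ on $Y+B(h^\mu)$ for small $h$.

Fix $k_-<k\le k_+$. Choose $v_1,v_2,\ldots\in Y$ successively, with $|v_b-v_a|_{v_a,k}>1$ for $a<b$, until this is no longer possible. The process terminates by \eqref{n1}. Put $R_a(y)=2+|y-v_a|_{v_a,k}$. By \eqref{R0}, the sets $\{|y-v_a|_{v_a,k}\le R_0\}$ cover $\{\tau\ge k\}$. We need three bounds, in which the exponents do not depend on $N$ or $\delta$:
\begin{gather*}
\#\{a:R_a(y)\le R\}\le R^C,\qquad2^{k-\tau(y)}\le R_a(y)^C,\\
2^{\tau(y)-k}\le C_\delta R_a(y)^C\quad\text{for }y\in H(v_a,k,\delta).
\end{gather*}
For the first, \eqref{n2} shows that, in the norm attached to any one of the points counted, these points are $R^{-C}$-separated and lie in a ball of radius $R^C$. The second follows from \eqref{n1}. For the third we may assume $\tau=\tau(y)>k$, and take $v'\in Y$ with $|y-v'|_{v',\tau}\le1$. Then \eqref{n1} and \eqref{n2} give
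\[\delta<|y-v'|_{v_a,k}\le R_a(y)^C2^{-c(\tau-k)}.\]

For a sufficiently large $N$ we therefore have
\[\sum_aR_a^{-2N}\le C_1\min(1,2^{\tau-k}),\qquad\sum_a\one_{H(v_a,k,\delta)}R_a^{-2N}\le C_\delta2^{-|\tau-k|}.\]
Take $\delta_0=1/(2C_1)$, sum \eqref{local} over $a$, and absorb the term $\frac12\int_{\tau\ge k}|f|^2$. This gives
\[\int_{\tau\ge k}|f|^2\le C\int2^{-|\tau-k|}|f|^2.\]
Multiply by $2^{\theta'(k-k_-)}$, where $0<\theta'\le\frac12$, and sum over $k_-<k\le k_+$. We obtain
\[\int\frac{2^{\theta'(\tau-k_-)}-1}{\theta'\log2}\,|f|^2\le C\int2^{\theta'(\tau-k_-)}|f|^2,\]
with $C$ independent of $\theta'$. For small $\theta'$ this implies $\int2^{\theta'(\tau-k_-)}|f|^2\le2\int|f|^2$. Since $2^{k_+-k_-}\ge\frac14h^{\sigma_1-\sigma_2}$, the lemma follows.
\end{proof}

\section{An estimate near the trapped set}\label{near}

The following bound for Sylvester's equation, and its Fourier-analytic proof, go back to Bhatia-Davis-McIntosh \cite{bdm}. It will let us localize at the scale $h^\mu\ll\sqrt h$ using only the ordinary calculus.

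\begin{lem}\label{syl}
Let $a=(a_1,\dots,a_d)$ and $b=(b_1,\dots,b_d)$ each be a tuple of commuting self-adjoint operators. Let $G$ be a bounded operator with $\|b_lG-Ga_l\|\le\delta$ for all $l$. If $S,S'\subset\R^d$ are Borel sets at distance at least $R$, then
\[\|\one_{S'}(b)\,G\,\one_S(a)\|\le C_d\,\delta/R.\]
\end{lem}

\begin{proof}
We may assume that $R=1$ and that $S$ and $S'$ are bounded. Put $G'=\one_{S'}(b)G\one_S(a)$. Let $\psi\in C^\infty(\R^d)$ vanish near $0$ and equal $1$ for $|t|\ge\frac12$. The function $\psi(t)t_l/|t|^2$ is a symbol of order $-1$, so it equals $\int e^{is\cdot t}\phi_l(s)\,ds$ for some $\phi_l\in L^1$. The function $s\mapsto e^{is\cdot b}G'e^{-is\cdot a}$ has Fourier transform supported in $\{|t|\ge1\}$. Hence
\[G'=\sum_l\int\phi_l(s)\,e^{is\cdot b}(b_lG'-G'a_l)e^{-is\cdot a}\,ds.\qedhere\]
\end{proof}

Fix a neighborhood $\Omega\Subset X^\circ$ of $\pi(K)$, and $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $\pi(K)$. Take $\U$ so small that $\chi=1$ near $\pi(\varphi_t(\overline\U))$ for $|t|\le t_0$. Put
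\[U=e^{-it_0P/2h},\qquad r=h^\sigma.\]

Choose $cr$-separated points $\rho_j\in T^*X^\circ$, and real functions $\chi_j$ supported within distance $r$ of $\rho_j$, whose derivatives of order $l$ are $\Oh(r^{-l})$. We require that $\sum\chi_j^2$ be an $h$-independent function with values in $[0,1]$, equal to $1$ near $\overline\U\cup\varphi^{-1}(\overline\U)$ and supported close to that set. Assign to each $j$ one of finitely many charts on $X^\circ$. Let $Q_j\colon L^2(X)\to L^2(\R^{d+1})$ be the Weyl quantization of $\chi_j$ in that chart, acting on half-densities and preceded by a fixed spatial cutoff supported where $\chi=1$. Put $Q=(Q_j)_j$.

Since $\sigma<\frac12$, the standard calculus and Egorov's theorem \cite[Chapters 4, 11, 14]{z1} give the following, uniformly in the indices.
\begin{enumerate}
\item[(a)] $Q^*Q=\Op(\sum\chi_j^2)+\Oh(h^{1-2\sigma})$. In particular $\|Q\|\le1+Ch^{1-2\sigma}$.
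\item[(b)] $U_{kj}=Q_kUQ_j^*$ is $\Oh(h^\infty)$ unless $\dist(\varphi\rho_j,\rho_k)\le C_0r$, in which case we write $j\to k$.
\item[(c)] Let $a$ lie in a bounded subset of $C_0^\infty(T^*X^\circ)$, and let $\ell$ be an affine function in the chart of $Q_j$, with Weyl quantization $\ell^w$. If $a-\ell=\Oh(r^{1+\alpha})$ within distance $2r$ of $\rho_j$, then
\[Q_j\Op(a)-\ell^wQ_j=\Oh(h^{1-\sigma}).\]
\end{enumerate}
For (c), note that the derivatives of order $l$ of $(a-\ell)\chi_j$ are $\Oh(r^{1+\alpha-l})$, that composing with $Q_j$ produces errors of size $h/r$, and that $r^{1+\alpha}=h/r=h^{1-\sigma}$.

Each index has boundedly many successors and predecessors under $\to$. Hence an operator matrix with entries only at the positions $j\to k$ has norm at most $C$ times the largest norm of an entry. Let $\Pi$ be the projection of $\bigoplus_jL^2(\R^{d+1})$ onto the components with $\rho_j\in\U$, and put
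\[M=\Pi\,QUQ^*\,\Pi,\qquad N=\lceil\log_2(1/h)\rceil.\]

\begin{lem}\label{decay}
There is $\theta>0$ such that $\|M^{4N}\|\le Ch^\theta$.
\end{lem}

\begin{proof}
By (b), we may discard the entries of $M$ with $j\not\to k$. By (a), all products of $\Oh(L)$ copies of $M$ and of orthogonal projections are uniformly bounded.

\textbf{Step 1.} Let $j_0\to\dots\to j_{4N}$ be a chain with all $\rho_{j_i}\in\U$. By \eqref{dist}, the numbers $\delta_i=\dist(\rho_{j_i},\Gamma_-)$ satisfy $\delta_{i+1}\ge2\delta_i-Cr$. They are bounded, so $\delta_i\le C(r+2^{-N})\le Cr$ for $i\le3N$. Likewise $\dist(\rho_{j_i},\Gamma_+)\le Cr$ for $i\ge N$. Hence $\dist(\rho_{j_i},\wK)\le C_1r$ for $N\le i\le3N$.

Let $M_1$ be the compression of $M$ to the indices with $\dist(\rho_j,\wK)\le C_1r$. We have shown that $M^{4N}=M^NM_1^{2N}M^N$, so it suffices to bound $M_1^{2N}$. From now on we use only these indices.

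\textbf{Step 2.} Choose $q_j\in\wK$ within distance $C_1r$ of $\rho_j$. In the chart of $Q_j$, let $y_j(\rho)\in E^u(q_j)$ and $\eta_j(\rho)\in E^s(q_j)$ be the components of $\rho-q_j$ in the splitting $E^u\oplus E^s\oplus E^0$. They form part of a system of affine symplectic coordinates. Thus $y_j^w$ and $\eta_j^w$ are jointly unitarily equivalent to $y$ and $-ih\nabla_y$ on $L^2(E^u(q_j)\times\R)$.

For $j\to k$, define an affine map $E^u(q_j)\to E^u(q_k)$ by
\[\ell(y)=y_k(\varphi q_j)+dy_k\,d\varphi(q_j)\,y.\]
Since $\dist(\varphi q_j,q_k)=\Oh(r)$ and $m(A_{t_0})\ge10$, its linear part expands lengths by a factor at least $8$, and $|\ell(0)|\le C_2r$. By Lemma \ref{holder}, $d\varphi(q_j)$ maps $\ker dy_j$ to within angle $\Oh(r^\alpha)$ of $\ker dy_k$. Taylor's formula therefore gives
\begin{equation}\label{affine}
y_k(\varphi\rho)=\ell(y_j(\rho))+\Oh(r^{1+\alpha})\qquad\text{when }\dist(\rho,q_j)=\Oh(r).
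\end{equation}
Let $a$ be the product of $y_k$ with a fixed cutoff equal to $1$ near $\rho_k$. Apply (c) to $a$ and $Q_k$, then use $\Op(a)U=U\Op(a\circ\varphi)+\Oh(h)$, and then apply (c) to $a\circ\varphi$ and $Q_j$. We obtain
\begin{equation}\label{inter}
y_k^w\,U_{kj}-U_{kj}\,\ell(y_j^w)=\Oh(h^{1-\sigma}).
\end{equation}

Put $Y_j=\Lambda^u_{q_j}\cap B(C_2r)$. We claim that
\begin{equation}\label{incl}
\ell^{-1}(Y_k)\subset Y_j+B(Cr^{1+\alpha}).
\end{equation}
Indeed, let $v'\in Y_k$ and $\rho=\varphi^{-1}\Phi_{q_k}(v')\in\wK$. Then $\dist(\rho,q_j)=\Oh(r)$, and \eqref{affine} gives $y_j(\rho)=\ell^{-1}(v')+\Oh(r^{1+\alpha})$. The leaf $\mathcal W^{cs}(\rho)$ meets the local unstable manifold of $q_j$ at a point $\Phi_{q_j}(v)\in\wK$ with $v=\Oh(r)$. This leaf has bounded curvature, and at $\rho$ it makes an angle $\Oh(r^\alpha)$ with $\ker dy_j$. Hence $v=\ell^{-1}(v')+\Oh(r^{1+\alpha})$. In particular $|v|\le\frac14C_2r+o(r)$, so $v\in Y_j$, which proves \eqref{incl}.

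\textbf{Step 3.} Let $\Pi^u_R=\bigoplus_j\one_{Y_j+B(R)}(y_j^w)$. Suppose that $R\ge h^\mu$, that $\dist(y,Y_j)>R$, and that $\dist(y',Y_k)\le2R$. Since $r^{1+\alpha}=o(h^\mu)$, \eqref{incl} gives $\dist(\ell^{-1}(y'),Y_j)\le R/2$. Hence $|y'-\ell(y)|\ge R$. By \eqref{inter} and Lemma \ref{syl},
\[\|\Pi^u_{2R}\,M_1(\Id-\Pi^u_R)\|\le Ch^{1-\sigma-\mu}.\]
For $R\ge1$ we also have $\|(\Id-\Pi^u_R)M_1\|\le Cr$, because $0\in Y_k$ and $y_k^wQ_k=\Oh(r)$. Apply the first bound with $R=h^\mu,2h^\mu,\dots,2^{N-1}h^\mu$, and then the second. Since $1-\sigma-\mu\le\sigma$, we get
\[\|M_1^N(\Id-\Pi^u_{h^\mu})\|\le CLh^{1-\sigma-\mu}.\]

The adjoint $M_1^*$ is built in the same way from $U^{-1}$. Increase $C_2$ if necessary, put $Z_j=\Lambda^s_{q_j}\cap B(C_2r)$, and let $\Pi^s_R=\bigoplus_j\one_{Z_j+B(R)}(\eta_j^w)$. The same argument gives
\[\|(\Id-\Pi^s_{h^\mu})M_1^N\|\le CLh^{1-\sigma-\mu}.\]
Consequently
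\[M_1^{2N}=M_1^N\,\Pi^u_{h^\mu}\Pi^s_{h^\mu}\,M_1^N+\Oh(Lh^{1-\sigma-\mu}).\]
Since $C_2r\le h^{1/4}$, Lemma \ref{fup} gives $\|\Pi^u_{h^\mu}\Pi^s_{h^\mu}\|\le Ch^\theta$. As $\mu<1-\sigma$, this completes the proof.
\end{proof}

We now convert this decay into a stationary estimate.

\begin{lem}\label{micro}
There are $\theta>0$ and semiclassical pseudodifferential operators $G_0$ and $G_1$ of order $0$, compactly supported in $\Omega$, with the following properties. The operator $G_0$ is the identity microlocally near $K$, and $\WF_h(G_1)\cap\Gamma_+\cap S^*X^\circ=\varnothing$. For small $h$, $0\le\nu\le1$, $w=1-ih\nu$ and $u\in H^2(\Omega)$,
\begin{equation}\label{main}
\|G_0u\|\le Ch^{-C\nu}\left(\frac Lh\|(P-w)u\|_{L^2(\Omega)}+L^{\frac12}\|G_1u\|+h^\theta\|u\|_{L^2(\Omega)}\right).
\end{equation}
\end{lem}

\begin{proof}
Put $v=Qu$ and $\lambda=e^{-it_0w/2h}$, so that $|\lambda|=e^{-t_0\nu/2}$. Duhamel's formula gives
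\[\lambda\chi u-U\chi u=\frac i{2h}\int_0^{t_0}e^{-i(t_0-s)P/2h}e^{-isw/2h}(P-w)\chi u\,ds.\]
Apply $\Pi Q$ to both sides. The commutator $[P,\chi]$ contributes $\Oh(h^\infty)$, by the choice of $\U$. Using (a) and (b), we find
\[\lambda\Pi v=\Pi QUQ^*(\Pi v+b)+e,\]
where
\[\|e\|\le Ch^{-1}\|(P-w)u\|_{L^2(\Omega)}+Ch^{1-2\sigma}\|u\|_{L^2(\Omega)}.\]
Here $b$ consists of the components $v_j$ such that $\rho_j\notin\U$ and $j\to k$ for some $\rho_k\in\U$.

These points $\rho_j$ lie within distance $o(1)$ of the compact set $\varphi^{-1}(\overline\U)\setminus\U$, which is disjoint from $\Gamma_+\cap S^*X^\circ$ by \eqref{block}. Let $G_1$ be the identity microlocally near this compact set and microsupported close to it. Then
\[\|b\|\le C\|G_1u\|+\Oh(h^\infty)\|u\|_{L^2(\Omega)}.\]

Define $s_0=0$ and $\lambda s_{i+1}=\Pi QUQ^*(s_i+b)$. Since $s_i$ is orthogonal to $b$,
\[\|s_{i+1}\|^2\le|\lambda|^{-2}(1+Ch^{1-2\sigma})\left(\|s_i\|^2+\|b\|^2\right).\]
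Hence $\|s_{4N}\|\le Ch^{-C\nu}L^{\frac12}\|b\|$. On the other hand,
\[\lambda(\Pi v-s_{i+1})=M(\Pi v-s_i)+e,\]
so Lemma \ref{decay} gives $\|\Pi v-s_{4N}\|\le Ch^{-C\nu}(h^\theta\|v\|+L\|e\|)$. Finally, take $G_0$ microsupported in $\U$. By (a),
\[\|G_0u\|\le C\|\Pi v\|+Ch^{1-2\sigma}\|u\|_{L^2(\Omega)}.\]
Combining these bounds and decreasing $\theta$ proves \eqref{main}.
\end{proof}

The proof of Lemma \ref{micro} involves only a neighborhood of $K$. It applies to any locally maximal hyperbolic set of a geodesic flow which satisfies our hypotheses and is invariant under time reversal, with $\Gamma_\pm$ defined locally. In that generality (iii) cannot be dropped.

To see this, take the mapping torus of a matrix in $SL_2(\mathbb Z)$ with eigenvalues $e^{\pm a}$, $a>0$. Give it the Sol metric
\[dt^2+e^{2at}dy_1^2+e^{-2at}dy_2^2,\]
where $y_1,y_2$ are eigencoordinates. (This geodesic flow was studied by Bolsinov-Taimanov \cite{bt}.) Let $K$ consist of the covectors $\pm dt$. Planes containing $\D_t$ have curvature $-a^2$, so $K$ is hyperbolic and satisfies (i) with $\kappa=1$. It is locally maximal: on the universal cover the momenta dual to $y_1,y_2$ are conserved, and both must vanish on a geodesic along which $t$ takes all real values. The topological entropy on $K$ is $a$ and the unstable Jacobian grows at rate $2a$, so $\mathcal P(1/2)=0$. For $h^{-1}\in2\pi\mathbb N$, the function $u=e^{it/h}$ satisfies $Pu=u$ and $\WF_h(u)\subset K$. Thus \eqref{main} fails.

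\section{Proof of the theorem}

We use the standard elliptic and propagation estimates \cite[Theorems E.33 and E.47]{dzw}. For the operators below, which have nonpositive imaginary part, they bound $u$ microlocally at a point in two situations. At an elliptic point, $u$ is bounded by the right side of the equation. At a characteristic point, $u$ is bounded by its size at any earlier point of the same trajectory, plus $h^{-1}$ times the right side. When the principal symbol is real, a later point may be used instead. The errors are $\Oh(h^\infty)$ times a local $L^2$ norm of $u$.

We begin with \eqref{theo}. Put $s=\frac12+\eps$. Multiplying $g$ by a constant, we may assume that $\beta_0=1$. For $z$ in a compact subset of $(0,\infty)$, the estimate is the limiting absorption principle \cite[Proposition 14]{me}. So we put $h=z^{-1/2}$ and $R=(P-1-ih^2\beta)^{-1}$, and we must show that $\|x^sRx^s\|\le CL/h$ for small $h$.

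The estimate of Cardoso-Vodev \cite[(1.5)]{cv}, in the form used in \cite[Section 4]{da}, is as follows. If $\chi_0\in C_0^\infty(X^\circ;[0,1])$ equals $1$ on a sufficiently large compact set, and $V=x^{2s}(1-\chi_0)^2$, then
\begin{equation}\label{cvest}
\|V^{\frac12}RV^{\frac12}\|\le C/h
\end{equation}
for small $h$ and $0<\beta\le1$. We take $\chi_0=1$ on $\Omega$, and introduce the damped resolvent
\[R_V=(P-1-ih^2\beta-ihV)^{-1}.\]

Let $u=R_Vf$, and write $f_*=h^{-1}\|x^{-s}f\|$ and $u_*=\|x^su\|$. Taking the imaginary part of $\langle f,u\rangle$ gives
\begin{equation}\label{flux}
\|V^{\frac12}u\|^2\le f_*u_*.
\end{equation}
The same holds for $R_V^*$. Thus $h\|V^{\frac12}R_Vx^s\|^2$ and $h\|x^sR_VV^{\frac12}\|^2$ are both at most $\|x^sR_Vx^s\|$. By \eqref{cvest} and the identity
\[R=R_V-ihR_VVR_V-h^2R_VVRVR_V,\]
we conclude that $\|x^sRx^s\|\le C\|x^sR_Vx^s\|$. It therefore suffices to prove that $u_*\le CLf_*$.

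We have $(P-1)u=f+ih^2\beta u+ihVu$. Every unit speed geodesic outside $K$ enters $\{V>0\}$ in the future or in the past. So if $G$ is a compactly supported pseudodifferential operator of order $0$ with $\WF_h(G)\cap K=\varnothing$, the elliptic and propagation estimates, together with \eqref{flux}, give
\begin{equation}\label{off}
\|Gu\|\le C\left(\sqrt{f_*u_*}+f_*+hu_*\right).
\end{equation}
This applies to $G=G_1$ and to $G=\chi_0-G_0$.

Since $V=0$ on $\Omega$, we have $\|(P-1)u\|_{L^2(\Omega)}\le Ch(f_*+hu_*)$. Also $u_*\le\|V^{\frac12}u\|+C\|\chi_0u\|$. Combining these with \eqref{flux}, \eqref{off}, and \eqref{main} for $\nu=0$, we obtain
\[u_*\le C\left(Lf_*+\sqrt{Lf_*u_*}+(h^\theta+Lh)u_*\right).\]
For small $h$ this gives $u_*\le CLf_*$, and \eqref{theo} is proved.

To prove \eqref{strip}, take $\Omega\subset\{W=0\}$. Let $w=1-ih\nu$, and suppose that $u\in H^2(X)$ solves $(P-iW-w)u=f$. A backward trajectory starting in $S^*X^\circ\setminus\Gamma_+$ reaches $\{W>0\}$, where the operator is elliptic. A backward trajectory starting in $S^*X^\circ\cap\Gamma_+$ converges to $K$. Hence, for any $\chi_1\in C_0^\infty(X^\circ)$,
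\begin{align*}
\|G_1u\|&\le Ch^{-1}\|f\|+\Oh(h^\infty)\|u\|,\\
\|\chi_1u\|&\le C\|G_0u\|+Ch^{-1}\|f\|+\Oh(h^\infty)\|u\|.
\end{align*}
Take $\chi_1=1$ on $\{W\ne1\}$. Then
\[(P-i-w)(1-\chi_1)u=(1-\chi_1)f-[P,\chi_1]u,\]
so $\|(1-\chi_1)u\|\le C\|f\|+Ch\|u\|$. Together with \eqref{main}, these bounds give
\[\|u\|\le Ch^{-C\nu}\left(Lh^{-1}\|f\|+h^\theta\|u\|\right).\]
If $\nu\le\gamma$ and $C\gamma<\theta$, the last term can be absorbed. The operator $P-iW-w$ is a relatively compact perturbation of the invertible operator $P-i-w$, so it is Fredholm of index zero. It is therefore invertible, and \eqref{strip} holds.

\section{Local smoothing}

The inequality \eqref{smooth} is deduced from \eqref{theo} in \cite[Section 6]{da}, by an argument which makes no further use of the trapped set. We record here a version with a logarithmic loss. Put
\[\phi(z)=(2+z)^{\frac14}\left(\log(2+z)\right)^{-\frac12}.\]
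Then, under the hypotheses of the theorem,
\begin{equation}\label{logsmooth}
\int_0^T\left\|x^{\frac12+\eps}\phi(-\Delta_g)e^{it\Delta_g}u\right\|^2_{L^2(X)}dt\le C_T\|u\|^2_{L^2(X)}.
\end{equation}

The part of $u$ with spectrum in $[0,1)$ satisfies \eqref{logsmooth} trivially. For an interval $I\subset[1,\infty)$, Stone's formula and \eqref{theo} give
\[\left\|x^{\frac12+\eps}\one_I(-\Delta_g)\right\|^2\le C|I|\sup_I\phi^{-2}.\]
Let $G=x^{\frac12+\eps}(\phi\one_{[1,z_1]})(-\Delta_g)$. Since $\phi$ is comparable to a constant on each interval of length one, we have
\[\|G\,\one_I(-\Delta_g)\,G^*\|\le C|I|\]
when $|I|\le1$. By additivity the same holds for all intervals, with $C$ independent of $z_1$. Kato's smoothness criterion \cite[Theorem XIII.25]{rs} now gives $\int_\R\|Ge^{it\Delta_g}u\|^2dt\le C\|u\|^2$. Letting $z_1\to\infty$ proves \eqref{logsmooth}.

\end{document}
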